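\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SV}{\mathrm{SV}}
\newcommand{\Van}{\mathrm{Van}}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}

\title{The Shpilka--Volkovich Generator Hits\\
Oblivious Branching Programs of Bounded Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Shpilka--Volkovich generator with parameter $l=w^3+2w$ hits
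all read-once oblivious algebraic branching programs (ROABPs) of width $w$,
whatever the field, the degree, and the number and order of the variables. Hu,
van Melkebeek, and Morgan had obtained a hitting property for those ROABPs that
contain a monomial of degree at most $l+1$, and asked whether the degree
restriction can be removed. Our answer gives explicit hitting sets of polynomial
size for constant-width ROABPs in unknown order, where the established bound was
$n^{O(\log n/\log\log n)}$.

We also show that a constant seed length suffices for oblivious programs of
constant width that read each variable a constant number of times. For
polynomials that do have a monomial of degree at most $l+1$, we raise the width
that the generator is known to handle from linear to exponential in $l$, which
is optimal up to the base.
\end{abstract}

\section{Overview}\label{s.overview}

In blackbox polynomial identity testing (PIT), an algorithm evaluates an unknown
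polynomial $p\in\F[x_1,\dots,x_n]$ from a known class and must decide whether
$p$ is zero. A deterministic algorithm amounts to an explicit \emph{hitting
set}, a set of points on which no nonzero member of the class vanishes entirely.
Hitting sets usually come from \emph{generators}, which are polynomial maps $G$
in a few seed variables. A generator \emph{hits} the class if $p(G)\ne0$ for
every nonzero member $p$. This paper concerns the generator of Shpilka and
Volkovich \cite{SV15}.

\begin{definition}[SV generator]
Fix distinct abscissas $a_1,\dots,a_n\in\F$. Let $v(y)=(L_1(y),\dots,L_n(y))$ be
the vector of their Lagrange interpolants, so that $v(a_i)$ is the $i$-th unit
vector. For $l\ge0$, the generator with seed $y_1,z_1,\dots,y_l,z_l$ is
\[ \SV^l=z_1v(y_1)+\dots+z_lv(y_l). \]
Its \emph{vanishing ideal} $\Van[\SV^l]$ consists of the polynomials $p$ with
$p(\SV^l)=0$.
\end{definition}

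All our results hold for every field and every choice of abscissas. We describe
branching programs by matrix products; the usual definition by layered graphs
takes this form after padding with zeroes.

\begin{definition}[oblivious programs]
A \emph{read-$k$ product} of width $w$ over a field $K$ is a product
$M=B_1\cdots B_m$ of $w\times w$ matrices in which each factor is either
constant, or labeled by a variable $x_i$ and has entries in $K[x_i]$. No variable
may label more than $k$ factors. A \emph{read-$k$ oblivious algebraic branching
program} of width $w$ computes $u^{\mathsf T}Mu'$ for such a product $M$ and
constant vectors $u,u'$. For $k=1$ the program is called an \emph{ROABP}.
\end{definition}

Hu, van Melkebeek, and Morgan \cite{HMM24} determined a generating set for
$\Van[\SV^l]$ and a membership test for its multilinear part. Their new
application to derandomization is that $\SV^l$ hits the ROABPs of width below
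$l/3+1$ \emph{that contain a monomial of degree at most $l+1$}. As they note, the
restriction is severe, because $\SV^{l+1}$ hits every polynomial with such a
monomial. They left open whether the restriction can be dropped or whether the
generator has an inherent weakness on ROABPs of constant width.

\paragraph{Read-once programs.}
Our main result shows that there is no such weakness.

\begin{theorem}[ROABP hitting property]\label{thm.main}
If $l\ge w^3+2w$, then $\SV^l$ hits the polynomials computed by ROABPs of width
$w$, of any degree and in any variable order.
\end{theorem}

In particular, \emph{every} nonzero element of $\Van[\SV^l]$ requires ROABP width
greater than $l^{1/3}-1$ in every order. Since the seed length does not depend
on $n$, we obtain blackbox PIT in polynomial time for constant width.

\begin{corollary}[hitting set]\label{cor.main}
Let $d\ge1$ and $|\F|>n^2d$. The $n$-variate ROABPs of width $w$ and individual
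degree at most $d$, in unknown order, have an explicit hitting set of size
$(n^2d+1)^{2w^3+4w}$.
\end{corollary}

A smaller field can be replaced by an extension, as usual.

Whitebox PIT for ROABPs is in polynomial time \cite{RS05}. In the blackbox
setting, following \cite{FS13,FSS14}, Agrawal, Gurjar, Korwar, and Saxena
\cite{AGKS15} achieved size $(ndw)^{O(\log n)}$ in unknown order. Guo and Gurjar
\cite{GG20} improved this; for constant width and characteristic zero or large,
their bound is $n^{O(\log n/\log\log n)}d^{O(1)}$. Polynomial size was known for
constant width under additional assumptions:
\begin{itemize}
\item the order is known and the characteristic is zero or large \cite{GKS17};
\item all factors are invertible, or the width is two \cite{AGKS15};
\item the factors commute \cite{FSS14}.
\end{itemize}
Corollary~\ref{cor.main} needs none of these. In small characteristic it is, to
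our knowledge, new even when the order is known.

\paragraph{Multiple reads.}
At the price of a worse dependence on the width, the result extends to any
constant number of reads.

\begin{theorem}[read-$k$ hitting property]\label{thm.readk}
For all $k,w\ge1$ there is an explicit $l=(2w)^{2^{O(k)}w}$ such that $\SV^l$
hits the polynomials computed by read-$k$ oblivious algebraic branching programs
of width $w$, of any degree and with any sequence of reads.
\end{theorem}

For constant $k$ and $w$ this again gives hitting sets of size $(nd)^{O(1)}$. The
previous construction, by Anderson, Forbes, Saptharishi, Shpilka, and Volk
\cite{AFSSV18}, has size $2^{\tilde O(n^{1-1/2^{k-1}})}$ for polynomial degree
and needs to know the sequence of reads. A sum of $k$ ROABPs of width $w$ in
different orders is a read-$k$ program of width $kw$, so the theorem also covers
such sums, for which the bound of \cite{GKST17} is quasipolynomial.

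\paragraph{Low-degree monomials.}
Our third result returns to the setting of \cite{HMM24} and improves the bound
there exponentially, while allowing almost twice the degree.

\begin{theorem}[exponential lower bound]\label{thm.exp}
Let $0\le\Delta\le l$ and $h=\lfloor(l+1-\Delta)/2\rfloor$. Every polynomial in
$\Van[\SV^l]$ that contains a monomial of degree at most $l+1+\Delta$ requires
ROABP width at least $\max\{h+1,(4/3)^h\}$ in every order.
\end{theorem}

For $\Delta=0$ the bound exceeds $l/3+1$ for all $l\ge1$. It is tight up to the
base of the exponential: for $n\ge 2l+1$, the generators of $\Van[\SV^l]$ found
in \cite{HMM24} have degree $l+1$ and are multilinear in $2l+1$ variables, so
they have width at most $2^l$. An exponential bound was previously known only for
\emph{some} order of the variables \cite{FSS14}.

\paragraph{Techniques.}
For Theorem~\ref{thm.main} we prove more, namely that the generator creates no
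new algebraic relation among the entries of a read-once product. This notion of
faithfulness is due to Beecken, Mittmann, and Saxena \cite{BMS13}; see also
\cite{ASSS16}. We do not use the Jacobian criterion, so the characteristic plays
no role.

Earlier analyses of general ROABPs split the program into shorter pieces and pay
for each level of a recursion whose depth grows with $n$. We recurse on the
\emph{rank} of the product, which takes only $w$ nonzero values. The window at a
position is the shortest run of subsequent factors that has the same rank as all
subsequent factors together. Our Window Lemma says that if a point is faithful to
each window together with the preceding variable, then all but $w^2$ variables
can be fixed to that point without creating a relation in the whole product.
Deleting the last factor of a window raises its rank, so the windows are handled
by induction.

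Induction on rank is a familiar device for matrix semigroups. It is used to
compute Zariski closures in \cite{HOPW18}, and in the matrix version
\cite{ANSW25} of Simon's factorization forests \cite{Sim90}. For invertible
factors, our dimension count is the classical argument for generating connected
algebraic groups \cite[Section~7.5]{Hum75}, and it has a linear counterpart in
the treatment of invertible factors in \cite{AGKS15}. Shifting a polynomial to
expose a monomial of small support goes back to \cite{SV15,ASS13}.

Theorem~\ref{thm.readk} uses the same induction with a weaker invariant, that the
ranks of all subproducts are preserved, together with a variant of the
subsequence argument of \cite{AFSSV18}. For Theorem~\ref{thm.exp} we reduce to a
polynomial that is linear in each direction $v(y)$. We then show that a suitable
partial derivative loses a quarter of the rank of Nisan's coefficient matrix
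\cite{Nis91}. The plan of lowering this rank by derivatives comes from
\cite{HMM24}, where each derivative lowers it by one.

\paragraph{Related recent work and further research.}
Hitting sets of polynomial size were recently found for noncommutative formulas
and branching programs \cite{Ope26,BLM26}, and in characteristic zero for
polynomials with few independent partial derivatives \cite{BLM26}. These do not
cover ROABPs. The former evaluate at matrices, and the latter class excludes even
the width-one polynomial $x_1\cdots x_n$.

A preprint of Singh and Singh \cite{SS26} announces a test for ROABPs in unknown
order with running time $n(wd)^{O(w^2)}$, in characteristic zero or above $2w$.
Its variable reduction (Corollary~3.6 there) asserts that an ROABP of width $w$
computes a polynomial in at most $w^2$ linear forms. This fails for
$x_1\cdots x_n$, so we do not regard that bound as established.

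We do not determine the least $l$ for which $\SV^l$ hits width $w$. For large $n$
it lies between $\log_2w$ and $w^3+2w$. In particular, it remains open whether
the linear relation between $l$ and $w$ in \cite{HMM24} survives without a degree
restriction. The hitting sets of \cite{GKS17} remain smaller than ours where they
apply, and so do the quasipolynomial ones when $w$ is large. A version of
Theorem~\ref{thm.exp} for all degrees would give size $(nd)^{O(\log w)}$ in
unknown order.

\paragraph{Organization.}
Section~\ref{s.faithful} collects the algebraic tools.
Section~\ref{s.roabp} derives Theorem~\ref{thm.main} from the Window Lemma, which
is proved in Section~\ref{s.window}. Theorems~\ref{thm.readk} and~\ref{thm.exp}
are proved in Sections~\ref{s.readk} and~\ref{s.exp}.

\section{Faithful Points}\label{s.faithful}

In this section we fix notation for algebraic relations and isolate the one
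property of the generator that Theorems~\ref{thm.main} and~\ref{thm.readk} use.

Let $\varphi$ be a finite tuple of elements of some extension of a field $K$. A
matrix counts as the tuple of its entries. We write $\Rel_K(\varphi)$ for the
prime ideal of polynomials $Q$ over $K$ with $Q(\varphi)=0$, and
$\trdeg_K(\varphi)$ for the transcendence degree of $K(\varphi)$ over $K$.

If $\varphi$ consists of polynomials over $K$, then substituting for their
variables can only enlarge $\Rel_K(\varphi)$. An equality
$\Rel_K(\varphi)=\Rel_K(\psi)$ persists when we apply the same polynomial map
over $K$ to both tuples, and when we pass to a subfield of $K$. We also need the
standard fact that a proper closed subvariety of an irreducible variety has
smaller dimension, in the following form.

\begin{fact}\label{fact.dim}
If $\Rel_K(\varphi)\subseteq\Rel_K(\psi)$, then
$\trdeg_K(\psi)\le\trdeg_K(\varphi)$, with equality if and only if the two ideals
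are equal.
\end{fact}

The next lemma, also standard, describes how the transcendence degree depends on
parameters.

\begin{lemma}[specialization]\label{lem.spec}
Let $\varphi(\xi,\theta)$ be a tuple of polynomials over $K$ in two sets of
variables. For a value $b$ of $\theta$ with coordinates in a field
$E\supseteq K$, put $\tau(b)=\trdeg_E\varphi(\xi,b)$, where the $\xi$ are
indeterminates over $E$. If $\Rel_K(b)\subseteq\Rel_K(b')$, then
$\tau(b')\le\tau(b)$. Here $b$ and $b'$ may lie in different fields.
\end{lemma}

\begin{proof}
A subtuple of $\varphi(\xi,b)$ satisfies a nonzero relation of degree at most $D$
over $E$ exactly when its power products of degree at most $D$ are linearly
dependent over $E$. The coefficients of these products, as polynomials in $\xi$,
form a matrix over $K[\theta]$ evaluated at $b$. Dependence means that certain
minors of the matrix lie in $\Rel_K(b)$. They then lie in $\Rel_K(b')$, so the
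same subtuple is algebraically dependent at $b'$.
\end{proof}

\begin{definition}[faithful point]
Let $\varphi$ be a tuple of polynomials in $\F[x_1,\dots,x_n]$ and let
$K\supseteq\F$. A point $\alpha\in K^n$ is \emph{faithful} to $\varphi$ if
$\Rel_\F(\varphi(\alpha))=\Rel_\F(\varphi)$. Equivalently,
$Q(\varphi)\ne0$ implies $Q(\varphi(\alpha))\ne0$ for every polynomial $Q$ over
$\F$.
\end{definition}

For $T\subseteq[n]$, let $\alpha^T$ be the point whose $i$-th coordinate is the
indeterminate $x_i$ if $i\in T$, and $\alpha_i$ otherwise. We say that the
variables $x_T=(x_i)_{i\in T}$ are \emph{freed}. We write $\sigma_m$ for $\SV^m$
viewed as a point over the field $K_m=\F(y_1,z_1,\dots,y_m,z_m)$. Part~(a) below
is the basic property of the generator from \cite{SV15}.

\begin{lemma}[freeing variables]\label{lem.free}
Let $T\subseteq[n]$ and $l\ge m+|T|$.
\begin{enumerate}
\item[(a)] If $f\in\F[x_1,\dots,x_n]$ and $f(\sigma_m^T)\ne0$, then
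$f(\sigma_l)\ne0$.
\item[(b)] If $\sigma_m$ is faithful to a tuple $\varphi$ that does not involve
$x_T$, then $\sigma_l$ is faithful to $(\varphi,x_T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), give each $i\in T$ its own index $t$ with $m<t\le l$, and substitute
$y_t\gets a_i$ and $z_t\gets x_i-(\sigma_m)_i$. Set the other $z_t$ with $t>m$ to
zero. This turns $\sigma_l$ into $\sigma_m^T$.

For (b), suppose that $Q(\varphi,x_T)=\sum_\mu Q_\mu(\varphi)x_T^\mu$ is nonzero.
Then some $Q_\mu(\varphi)$ is nonzero, and it stays nonzero at $\sigma_m$. Hence
$Q(\varphi,x_T)$ is nonzero at $\sigma_m^T$, and (a) applies.
\end{proof}

Taking $T=\emptyset$ shows that nonvanishing and faithfulness pass from
$\sigma_m$ to $\sigma_l$ for all $l\ge m$.

\section{Read-Once Programs}\label{s.roabp}

In this section we state the Window Lemma and use it to prove
Theorem~\ref{thm.main}. The rank of a polynomial matrix always means its rank
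over the field of rational functions.

Consider a product $M=A_1(x_1)\cdots A_n(x_n)$ of $w\times w$ matrices over $\F$.
Every nonconstant read-once product has this form once we absorb the constant
factors into their neighbors, ignore the unused variables, and rename the others.
For $0\le i\le j\le n$ let
\[ A_{i,j}=A_{i+1}\cdots A_j, \]
which is the identity when $i=j$. The rank of $A_{i,j}$ does not increase with
$j$.

\begin{definition}[window]
For $0\le i\le n$, let $e(i)$ be the least $j\ge i$ with
$\rank A_{i,j}=\rank A_{i,n}$. The \emph{window} at $i$ is $W_i=A_{i,e(i)}$.
\end{definition}

\begin{lemma}[Window Lemma]\label{lem.window}
Let $K\supseteq\F$, and suppose that $\alpha\in K^n$ is faithful to $(x_i,W_i)$
for every $i\in[n]$. Then there is a set $T\subseteq[n]$ with $|T|\le w^2$ such
that $\alpha^T$ is faithful to $M$.
\end{lemma}

The hypothesis concerns one window at a time. Different windows may become highly
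dependent at $\alpha$, as they must when $\alpha$ comes from a short seed.
Granting the lemma, we obtain the following strengthening of
Theorem~\ref{thm.main}.

\begin{theorem}[faithfulness]\label{thm.faithful}
Let $M$ be a read-once product over $\F$ of width $w$ and rank $s\ge1$. Then
$\sigma_l$ is faithful to $M$ for every $l\ge(w-s+1)(w^2+2)$.
\end{theorem}

\begin{proof}
We use downward induction on $s$. Put $m=(w-s)(w^2+2)$. By the induction
hypothesis, which is vacuous for $s=w$, the point $\sigma_m$ is faithful to every
read-once product of width $w$ and rank greater than $s$. Every point is faithful
to a constant matrix, so assume that $M$ has the form above.

We claim that $\sigma_{m+2}$ is faithful to each $(x_i,W_i)$. If $e(i)=i$, then
$W_i$ is constant and the claim follows from Lemma~\ref{lem.free}(b). Otherwise
write $W_i=W'A_{e(i)}$ with $W'=A_{i,e(i)-1}$. The minimality of $e(i)$ gives
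\[ \rank W'>\rank A_{i,n}\ge\rank M=s, \]
so $\sigma_m$ is faithful to $W'$. Neither $x_i$ nor $x_{e(i)}$ occurs in $W'$.
By Lemma~\ref{lem.free}(b), $\sigma_{m+2}$ is faithful to $(W',x_i,x_{e(i)})$, and
hence to its polynomial image $(x_i,W_i)$.

The Window Lemma now yields a set $T$ of size at most $w^2$ such that
$\sigma_{m+2}^T$ is faithful to $M$. By Lemma~\ref{lem.free}(a), so is $\sigma_l$
for every $l\ge m+2+w^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main} and Corollary~\ref{cor.main}]
Let $p=u^{\mathsf T}Mu'$ be nonzero. Then $M$ has rank at least one, so
$\sigma_l$ is faithful to $M$ for $l\ge w(w^2+2)$. As $p$ is a linear function of
the entries of $M$, we get $p(\sigma_l)\ne0$.

If $p$ has individual degree at most $d$, then $p(\sigma_l)$ has degree at most
$n^2d$ in each of the $2l$ seed variables. It is therefore nonzero somewhere on
$S^{2l}$, for any $S\subseteq\F$ of size $n^2d+1$. For $l=w^3+2w$, the image of
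this grid under $\SV^l$ is the required hitting set.
\end{proof}

The bound $w^3+2w$ for faithfulness is within a factor $O(w)$ of the best
possible. The LDU decomposition gives a read-once product of $w^2$ elementary
matrices whose entries are algebraically independent, and faithfulness to that
product requires $2l\ge w^2$.

\section{Window Lemma}\label{s.window}

We first describe the idea. Let the variables vary one by one from left to right,
with the later ones held at generic values, and consider the variety that $M$
sweeps out. Its dimension grows at most $w^2$ times. We free the variables at
which it grows and fix the others. The difficulty is that the later variables are
really held at $\alpha$, which is not generic. However, the dimension depends on
the later factors only through the column space of their product, and that space
is determined by the window.

Formally, let $E_i=\F(x_{i+1},\dots,x_n)$ and define
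\[ \delta_i=\trdeg_{E_i}(M),\qquad
   T=\{i\in[n]:\delta_i>\delta_{i-1}\}. \]
The fields $E_i$ shrink as $i$ grows, so
$0=\delta_0\le\delta_1\le\dots\le\delta_n\le w^2$. Hence $|T|\le w^2$.

\begin{proposition}\label{prop.window}
For $0\le i\le n$ and $e(i)\le j\le n$, we have $\trdeg_{E_i}(A_{0,j})=\delta_i$.
Moreover, $e(i-1)\le e(i)$ for every $i\in[n]$.
\end{proposition}

\begin{proof}
Over $E_i$, the column space of $A_{i,n}=A_{i,j}A_{j,n}$ is contained in that of
$A_{i,j}$. For $j\ge e(i)$ the ranks agree, so the spaces are equal, and
$A_{i,j}=A_{i,n}R$ for some matrix $R$ over $E_i$. Thus $A_{0,j}=MR$ and
$M=A_{0,j}A_{j,n}$. It follows that $A_{0,j}$ and $M$ generate the same field
over $E_i$, which is the first claim.

For the second, take $j=e(i)$ and multiply $A_{i,j}=A_{i,n}R$ by $A_i$ on the
left. This gives $\rank A_{i-1,e(i)}\le\rank A_{i-1,n}$, so $e(i-1)\le e(i)$.
\end{proof}

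\begin{proof}[Proof of the Window Lemma]
Let $P_i=A_{0,i}$ and $\widehat P_i=P_i(\alpha^T)$, both viewed as polynomial
matrices over $K$. We prove by induction on $i$ that
\begin{equation}\label{eq.inv}
\Rel_K\bigl(\widehat P_i\,W_i(\alpha)\bigr)=\Rel_K\bigl(P_i\,W_i(\alpha)\bigr).
\end{equation}
For $i=0$ the two matrices are the same. For $i=n$ the window is the identity, so
\eqref{eq.inv} says that $M(\alpha^T)$ and $M$ have the same relations over $K$.
They then have the same relations over $\F$, which proves the lemma.

Fix $i\in[n]$, assume \eqref{eq.inv} for $i-1$, and put $\omega=W_i(\alpha)$.

\medskip\noindent
\emph{Step 1: Dimensions for the unrestricted prefix.}
We have $P_iW_i=P_{i-1}A_iW_i=A_{0,e(i)}$ and $e(i)\ge e(i-1)$. By
Proposition~\ref{prop.window}, this matrix has transcendence degree $\delta_i$
over $E_i$, and $\delta_{i-1}$ over $E_{i-1}$. We deduce that
\begin{align}
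\trdeg_K(P_i\,\omega)&=\delta_i,\label{eq.a}\\
\trdeg_K\bigl(P_{i-1}A_i(\alpha_i)\,\omega\bigr)&=\delta_{i-1},\label{eq.b}\\
\trdeg_{K(x_i)}(P_i\,\omega)&\le\delta_{i-1}.\label{eq.c}
\end{align}
Each line applies Lemma~\ref{lem.spec} over $\F$ to $P_{i-1}A_i(x_i)\Theta$, where
$\Theta$ is a matrix of new variables. For \eqref{eq.a}, the parameters are the
entries of $\Theta$, and their values $W_i$ and $\omega$ have the same relations
by hypothesis. For \eqref{eq.b}, the parameters are $(x_i,\Theta)$, and their
values $(x_i,W_i)$ and $(\alpha_i,\omega)$ have the same relations by hypothesis.
For \eqref{eq.c}, the parameters are again $(x_i,\Theta)$, and the value
$(x_i,\omega)$ arises from $(x_i,W_i)$ by substitution.

\medskip\noindent
\emph{Step 2: Advancing the window.}
Multiply both matrices in the induction hypothesis on the right by
$A_{e(i-1),e(i)}(\alpha)$, which has entries in $K$. Since
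$W_{i-1}A_{e(i-1),e(i)}=A_iW_i$, we find that
$\widehat P_{i-1}A_i(\alpha_i)\omega$ and $P_{i-1}A_i(\alpha_i)\omega$ have the
same relations over $K$. By \eqref{eq.b},
\begin{equation}\label{eq.d}
\trdeg_K\bigl(\widehat P_{i-1}A_i(\alpha_i)\,\omega\bigr)=\delta_{i-1}.
\end{equation}

\medskip\noindent
\emph{Step 3: Fixing or freeing $x_i$.}
Suppose first that $i\notin T$. Then
$\widehat P_i=\widehat P_{i-1}A_i(\alpha_i)$ and $\delta_{i-1}=\delta_i$. By
\eqref{eq.d} and \eqref{eq.a}, the matrices $\widehat P_i\omega$ and $P_i\omega$
have the same transcendence degree over $K$. The former arises from the latter by
substitution, so Fact~\ref{fact.dim} gives \eqref{eq.inv}.

Suppose now that $i\in T$, so that $\widehat P_i=\widehat P_{i-1}A_i(x_i)$. Apply
Lemma~\ref{lem.spec} over $K$ to $\widehat P_i\omega$ with the single parameter
$x_i$, comparing the transcendental value $x_i$ with the value $\alpha_i$.
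Together with \eqref{eq.d} and \eqref{eq.c}, this gives
\[ \trdeg_{K(x_i)}(\widehat P_i\,\omega)\ \ge\ \delta_{i-1}\ \ge\
   \trdeg_{K(x_i)}(P_i\,\omega). \]
The matrix $\widehat P_i\omega$ arises from $P_i\omega$ by substituting for
variables other than $x_i$. By Fact~\ref{fact.dim}, the two matrices have the
same relations over $K(x_i)$, and therefore over $K$. This is \eqref{eq.inv}.
\end{proof}

\section{Multiple Reads}\label{s.readk}

In this section we prove Theorem~\ref{thm.readk}. A prefix may now share
variables with the window that follows it, so the Window Lemma does not apply. We
replace faithfulness by a weaker invariant. A \emph{subproduct} is a product of
consecutive factors, possibly empty.

\begin{definition}[rank-preserving point]
Let $M$ be a read-$k$ product over $K$. A point $\alpha\in K^n$ \emph{preserves
ranks} in $M$ if $\rank B(\alpha)=\rank B$ for every subproduct $B$ of $M$.
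\end{definition}

For any set $T$ we have $\rank B(\alpha)\le\rank B(\alpha^T)\le\rank B$.
Consequently, the remaining coordinates of $\alpha$ still preserve ranks after we
fix some variables to their values in $\alpha$, or after we move some variables
into the coefficient field. We use both operations freely. Put
\[ q=k^2w^2+1,\qquad b=2q+1,\qquad t=b^{kw+1},\qquad N=t^{8^k}. \]

\begin{lemma}\label{lem.support}
Let $M$ be a read-$k$ product of width $w$ over a field $K$, let $\alpha\in K^n$
preserve ranks in $M$, and let $Q$ be a polynomial over $K$ with $Q(M)\ne0$. Then
$Q(M(\alpha^T))\ne0$ for some set $T$ with $|T|<N$.
\end{lemma}

We first show how the theorem follows.

\begin{proof}[Proof of Theorem~\ref{thm.readk}]
Let $M$ be the product underlying the program, and let $m_r=(w-r+1)(N+1)$. We
show for $r=w+1,w,\dots,1$ that every subproduct of rank at least $r$ keeps its
rank at $\sigma_{m_r}$. For $r=w+1$ there is nothing to prove.

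Let $r\le w$, $\alpha=\sigma_{m_{r+1}}$, and $\beta=\sigma_{m_r}$. Subproducts of
rank above $r$ keep their rank at $\alpha$, and hence at $\beta$. Suppose that
some subproduct of rank $r$ loses rank at $\beta$, and take a shortest one. By
Lemma~\ref{lem.free}(a), no nonzero univariate polynomial vanishes at $\beta$, so
the subproduct has at least two factors. Write it as $BM'B'$, where $B$ and $B'$
are single factors.

By minimality, $BM'$ and $M'B'$ have rank at least $r$ at $\beta$. The Frobenius
rank inequality gives
\[ r>\rank(BM'B')(\beta)\ \ge\ r+r-\rank M'(\beta). \]
So $M'$ has rank above $r$, and so do all its subproducts. Thus $\alpha$
preserves ranks in $M'$.

Let $R$ be the set of at most two indices whose variables label $B$ or $B'$. A
nonzero $r\times r$ minor of $BM'B'$ has the form $Q(M')$ for a polynomial $Q$
over $K_{m_{r+1}}(x_R)$. By Lemma~\ref{lem.support} over this field, the minor is
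nonzero at $\alpha^{T\cup R}$ for some $T$ with $|T|<N$. By
Lemma~\ref{lem.free}(a) it is nonzero at $\beta$, a contradiction. This completes
the induction.

Hence $\sigma_{m_1}$ preserves ranks in $M$. One more application of
Lemmas~\ref{lem.support} and~\ref{lem.free}(a) shows that a nonzero
$u^{\mathsf T}Mu'$ stays nonzero at $\sigma_l$ for
$l=(w+1)(N+1)=(2w)^{2^{O(k)}w}$.
\end{proof}

To prove Lemma~\ref{lem.support}, we find many variables that are always read in
one order or its reverse. The following is a variant of the monotone, regularly
interleaving subsequences of \cite{AFSSV18}. We include a short proof. Within a
segment of consecutive factors, write $x\prec x'$ if every occurrence of the
label $x$ comes before every occurrence of the label $x'$.

\begin{proposition}\label{prop.passes}
Suppose that at least $t^{8^k}$ variables occur as labels in a read-$k$ product.
Then we can select $t$ of them, rename them $x_1,\dots,x_t$, and cut the product
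into at most $k$ segments with the following property. Every selected variable
occurs in every segment, and each segment satisfies either
$x_1\prec\dots\prec x_t$ or $x_t\prec\dots\prec x_1$.
\end{proposition}

\begin{proof}
We maintain a set of selected variables and a division into segments such that
each selected variable occurs in each segment. There can then be at most $k$
segments. Start with one segment and $t^{8^k}$ variables. Every step below passes
from $r^2$ selected variables to $r$ of them, for some $r$.

Suppose that $\prec$ is not a total order on the selected variables in some
segment. If it has a chain of size $r$, keep that chain. The segment is then
totally ordered and remains so. Otherwise the variables split into at most $r-1$
antichains, one of which has more than $r$ elements. Let $x^*$ be the member of
this antichain whose first occurrence in the segment is latest, and cut the
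segment just after that occurrence. Every other member $x$ occurs before the cut.
It also occurs after the cut, because $x\not\prec x^*$. Keep $r$ of these other
members.

There are at most $k$ steps of the first kind and $k-1$ of the second, after
which all segments are totally ordered. Number the variables according to the
first segment. For each further segment, the Erd\H{o}s--Szekeres theorem selects
$r$ out of $r^2$ variables that appear in monotone order. In total we take at
most $3k-2$ square roots, so at least $t$ variables remain.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.support}]
Choose a minimal $T$ with $Q(M(\alpha^T))\ne0$, and replace $M$ by $M(\alpha^T)$.
By minimality, every variable in $x_T$ occurs as a label, and
\begin{equation}\label{eq.kill}
Q(M)\text{ vanishes under }x_i\gets\alpha_i\text{, for each single }i\in T.
\end{equation}
Assume that $|T|\ge N$. We derive a contradiction in three steps.

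\medskip\noindent
\emph{Step 1: Reduction to one read.}
Apply Proposition~\ref{prop.passes} and move the unselected variables into the
coefficient field. By grouping consecutive factors, write the $a$-th segment as
$C_{a,1}(x_1)\cdots C_{a,t}(x_t)$ or as $C_{a,t}(x_t)\cdots C_{a,1}(x_1)$. Let
$D_i(x_i)$ be the block-diagonal matrix whose $a$-th block is $C_{a,i}$ in the
first case and $C_{a,i}^{\mathsf T}$ in the second. It has at most $kw$ rows.

For an interval $J\subseteq[t]$, let $D_J$ be the product of the $D_i$ with
$i\in J$, in increasing order. Each block of $D_J$ is a subproduct of $M$ or the
transpose of one. Hence $\alpha$ preserves ranks in $D_1\cdots D_t$. The blocks
of $D_{[t]}$ are the segments up to transposition, so $Q(M)$ is a polynomial in
the entries of $D_{[t]}$.

\medskip\noindent
\emph{Step 2: Reduction to invertible factors.}
Start with $J=[t]$ and divide $J$ into $b$ intervals of equal length. If the
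product over one of them has larger rank than $D_J$, replace $J$ by that interval
and repeat. This happens at most $kw$ times. As $t=b^{kw+1}$, we reach an
interval $J$ whose $b=2q+1$ parts give a factorization
\[ D_J=R_0S_1R_1S_2\cdots S_qR_q \]
in which every factor has rank $s=\rank D_J$. We have $s\ge1$, since otherwise
$M=0$ and the nonzero constant $Q(M)$ would violate \eqref{eq.kill}.

Move all variables except those of $S_1,\dots,S_q$ into the coefficient field,
and call the new field $K'$. Factor $R_j=U_jV_j$ over $K'$, where $U_j$ has $s$
columns and $V_j$ has $s$ rows. The $s\times s$ matrices $G_j=V_{j-1}S_jU_j$ are
labeled by disjoint nonempty sets of variables, and
\[ D_J=U_0\,G_1\cdots G_q\,V_q. \]
This matrix still has rank $s$ when the remaining variables are set to $\alpha$.
So every $G_j(\alpha)$ is invertible. Also, $Q(M)=Q'(G_1\cdots G_q)$ for some
polynomial $Q'$ over $K'$.

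\medskip\noindent
\emph{Step 3: Fixing one factor.}
For $0\le j\le q$, let
\[ H_j=G_1\cdots G_j\,G_{j+1}(\alpha)\cdots G_q(\alpha). \]
Each $H_{j-1}$ arises from $H_j$ by substitution, and
$0\le\trdeg_{K'}(H_j)\le s^2<q$. By Fact~\ref{fact.dim}, there is a $j\in[q]$
with $\Rel_{K'}(H_{j-1})=\Rel_{K'}(H_j)$. Cancelling the invertible constant
factors on the right gives
\[ \Rel_{K'}\bigl(G_1\cdots G_{j-1}G_j(\alpha)\bigr)=\Rel_{K'}(G_1\cdots G_j). \]
Let $Z$ be a matrix of new variables, and expand $Q'(ZG_{j+1}\cdots G_q)$ in the
variables of $G_{j+1},\dots,G_q$. The coefficients are polynomials in $Z$ over
$K'$. Since $Q(M)\ne0$, one of them is nonzero at $Z=G_1\cdots G_j$. It is then
also nonzero at $Z=G_1\cdots G_{j-1}G_j(\alpha)$. So $Q(M)$ stays nonzero when
all variables of $G_j$ are set to their values in $\alpha$, contradicting
\eqref{eq.kill}.
\end{proof}

\section{Low-Degree Monomials}\label{s.exp}

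In this section we prove Theorem~\ref{thm.exp}. For a partition $[n]=U\sqcup V$,
let $\rk_{U,V}(p)$ be the least $r$ such that $p=\sum_{a=1}^rf_a(x_U)g_a(x_V)$.
This is the rank of the coefficient matrix of $p$, with rows indexed by monomials
in $x_U$ and columns by monomials in $x_V$. It is unchanged by extending the
field and by translating the variables. If an ROABP of width $w$ for $p$ reads
$x_U$ before $x_V$, then splitting its product shows that $\rk_{U,V}(p)\le w$
\cite{Nis91}.

\begin{definition}[$v$-linear polynomial]
A polynomial $q\in K[x_1,\dots,x_n]$ over a field $K\supseteq\F$ is
\emph{$v$-linear} if $q(x+zv(y))$ has degree at most one in $z$, where $y$ and
$z$ are new variables.
\end{definition}

Setting $y=a_i$ shows that a $v$-linear polynomial is multilinear. Its partial
derivatives $\partial_iq$ are again $v$-linear. The proof has two ingredients.
The first extracts a $v$-linear polynomial of high degree from an element of the
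vanishing ideal.

\begin{lemma}\label{lem.extract}
Let $0\le\Delta\le l$, and let $p\in\Van[\SV^l]$ contain a monomial of degree at
most $l+1+\Delta$. Over some extension of $\F$ there is a nonzero homogeneous
$v$-linear polynomial $q$ of degree at least $l+1-\Delta$ such that
$\rk_{U,V}(q)\le\rk_{U,V}(p)$ for every partition.
\end{lemma}

\begin{proof}
Let $o_m$ be the least degree of a monomial in $p(\sigma_m+x)\in K_m[x]$. Thus
$o_0\le l+1+\Delta$. For $m\le l$, Lemma~\ref{lem.free}(a) gives $p(\sigma_m^T)=0$
whenever $|T|\le l-m$. So every monomial of $p(\sigma_m+x)$ involves more than
$l-m$ variables, and $o_m\ge l+1-m$. This inequality is trivially true for
$m=l+1$ as well.

If $o_{m+1}\le o_m-2$ held for all $m\le\Delta$, we would get
$o_0\ge2(\Delta+1)+(l-\Delta)>l+1+\Delta$. Hence $o_{m+1}\ge o_m-1$ for some
$m\le\Delta$. Let $e=o_m\ge l+1-\Delta$, and let $q$ be the homogeneous component
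of degree $e$ of $p(\sigma_m+x)$.

The component of $p(\sigma_m+zv(y)+x)$ of total degree $e$ in $(x,z)$ is
$q(x+zv(y))$. Each of its terms has degree at least $o_{m+1}\ge e-1$ in $x$, and
therefore degree at most one in $z$. So $q$ is $v$-linear.

Finally, the coefficient matrix of $\varepsilon^{-e}p(\sigma_m+\varepsilon x)$
has entries in $K_m[\varepsilon]$ and rank $\rk_{U,V}(p)$. At $\varepsilon=0$ it
becomes the coefficient matrix of $q$, and substitution cannot increase rank.
\end{proof}

The second ingredient says that on one side of any partition, every derivative
loses a constant fraction of the rank.

\begin{lemma}\label{lem.quarter}
Let $q$ be $v$-linear and $[n]=U\sqcup V$. The inequality
$\rk_{U,V}(\partial_iq)\le\frac34\rk_{U,V}(q)$ holds for all $i\in U$, or it
holds for all $i\in V$.
\end{lemma}

\begin{proof}
Write $q=\sum_{a=1}^rf_ag_a$ with $r=\rk_{U,V}(q)$. The $f_a$ form a basis of a
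space $\mathcal F\subseteq K[x_U]$, and the $g_a$ form a basis of a space
$\mathcal G\subseteq K[x_V]$. These are the column and row spaces of the
coefficient matrix, so they consist of multilinear polynomials. Let
$\nabla_U=\sum_{i\in U}L_i(y)\partial_i$, and define $\nabla_V$ likewise. The
coefficient of $z^2$ in $q(x+zv(y))$ vanishes, which reads
\begin{equation}\label{eq.second}
\sum_{a=1}^r\Bigl(f_a^{(2)}g_a+(\nabla_Uf_a)(\nabla_Vg_a)+f_ag_a^{(2)}\Bigr)=0.
\end{equation}
Here $f^{(2)}$ denotes the coefficient of $z^2$ in $f(x+zv(y))$.

Fix bases of $K[x_U]/\mathcal F$ and $K[x_V]/\mathcal G$. Let $\Phi_U(y)$ be the
matrix over $K[y]$ whose $a$-th row lists the coordinates of $\nabla_Uf_a$ modulo
$\mathcal F$, and define $\Phi_V(y)$ likewise. Both have $r$ rows and finitely
many nonzero columns. Project \eqref{eq.second} to the tensor product of the two
quotients. The outer terms disappear, leaving $\Phi_U^{\mathsf T}\Phi_V=0$. Hence
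$\rank\Phi_U+\rank\Phi_V\le r$ over $K(y)$. By symmetry, assume that
$\rank\Phi_U\le r/2$.

Let $i\in U$. Since the $g_a$ are linearly independent,
$\rho=\rk_{U,V}(\partial_iq)$ equals $\dim\partial_i\mathcal F$. At $y=a_i$ the
operator $\nabla_U$ becomes $\partial_i$. So the image of $\partial_i\mathcal F$
modulo $\mathcal F$ has dimension $\rank\Phi_U(a_i)\le r/2$. By multilinearity,
$\partial_i\mathcal F\cap\mathcal F$ lies in the kernel of $\partial_i$ on
$\mathcal F$, which has dimension $r-\rho$. Therefore $\rho\le r/2+(r-\rho)$,
that is, $\rho\le3r/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.exp}]
Suppose that $p$ is as in the theorem and has an ROABP of width $w$. Let $q$ be
given by Lemma~\ref{lem.extract}, and fix a monomial of $q$. It is multilinear of
degree at least $2h$. We can therefore cut the variable order into a prefix $U$
and a suffix $V$ that each contain at least $h$ variables of this monomial.

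Apply Lemma~\ref{lem.quarter} $h$ times. Each time, differentiate with respect to
an unused variable of the monomial on the side that the lemma provides. Such a
variable exists, and the derivative is nonzero and $v$-linear. We obtain integer
ranks $r_0,\dots,r_h$ with $r_0\le w$, $r_{j+1}\le\frac34r_j$, and $r_h\ge1$.
Hence $w\ge(4/3)^h$. As the ranks decrease strictly, also $w\ge h+1$.
\end{proof}

\end{document}
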